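\documentclass[12pt,twoside]{amsart}
\usepackage{amssymb}
\usepackage{a4wide}
\usepackage[T1]{fontenc}
\usepackage{times}

\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\Re{{\rm Re\,}}
\def\Im{{\rm Im\,}}
\def\be{\begin{equation}}
\def\ee{\end{equation}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\numberwithin{equation}{section}

\title[]{Plurisubharmonic averages and sharp inequalities of Mahler type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $0\leq\rho<1$ we find the minimum of $\iint e^{-\phi(x)-\phi^*(\xi)+\rho x\cdot\xi}$ over even convex functions, and all the minimizers. This gives the equality cases of the functional Mahler inequality and proves the symmetric case of the Faifman--Vernicos--Walsh conjecture on Funk balls. The inequality comes from a symplectic embedding.
\end{abstract}

\maketitle

\section{Introduction}

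Let $K=-K$ be a convex body in $\R^n$, with support function $h_K$ and polar
$$
K^\circ=\{\xi;\ h_K(\xi)\leq 1\}.
$$
Mahler conjectured that $|K||K^\circ|\geq 4^n/n!$. This value is attained by the Hanner polytopes, the bodies obtained from symmetric intervals by taking products, polars and invertible linear images. Bourgain and Milman \cite{BM} proved the inequality with some universal constant in place of $4$, and Kuperberg \cite{Ku} with $\pi$. Berndtsson \cite{Be} used complex integrals to show that
\be\label{bo}
\int_{\R^n} e^{-\phi}\int_{\R^n} e^{-\phi^*}\geq \pi^n
\ee
for an even convex function $\phi$ and its Legendre transform $\phi^*$.

Mahler's conjecture, with its equality cases, was proved in a recent preprint of OpenAI \cite{O1}. By an argument of Fradelizi and Meyer \cite{FM} it follows that \eqref{bo} holds with the sharp constant $4^n$. That argument lets the dimension tend to infinity and, as is pointed out in \cite{O1}, does not identify the extremal functions. (For unconditional functions they were found in \cite{FGMR}.) A second preprint \cite{O2} shows that $K\times K^\circ$ contains symplectic balls of every capacity less than 4.

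A stronger conjecture than Mahler's was made by Faifman, Vernicos and Walsh \cite[Conjecture 1.1]{FVW}, who proved it for unconditional bodies. It says that for $0<\rho<1$
\be\label{funk}
\int_{\rho K}|(K-x)^\circ|\,dx\geq \frac{2^n}{n!}\Big(\log\frac{1+\rho}{1-\rho}\Big)^n .
\ee
Up to a normalizing constant, the left side is the Holmes--Thompson volume of the ball of radius $-\log(1-\rho)$ about the origin in the Funk metric of $K$. The limit $\rho\to0$ is Mahler's inequality and the limit $\rho\to 1$ is Kalai's flag conjecture. Winter \cite{Wi} has recently deduced the second of these limiting cases from the first.

Here we prove that for all even convex $\phi$ and all $0\leq\rho<1$
\be\label{main}
\iint e^{-\phi(x)-\phi^*(\xi)+\rho\, x\cdot\xi}\,dx\,d\xi\geq \Big(\frac2\rho\log\frac{1+\rho}{1-\rho}\Big)^n ,
\ee
where the right side is $4^n$ if $\rho=0$, and we determine all cases of equality (Theorem \ref{A}). The integral in \eqref{main} was introduced by Faifman \cite{Fa}. For $\rho=0$ the new part of the theorem is the list of extremal functions. For $\rho>0$ it gives \eqref{funk} for all symmetric bodies and all radii, with equality only for Hanner polytopes. We prove moreover that \eqref{main} holds level by level, because each sublevel set of $\phi(x)+\phi^*(\xi)-\rho\, x\cdot\xi$ contains symplectic balls of the required size (Theorem \ref{B}). The embedding theorem of \cite{O2} is the case when $\rho=0$ and $\phi$ is the indicator of a body.

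We do not assume the theorems of \cite{O1} and \cite{O2}, but we use several of their ideas. The most important one is to combine a Lelong number estimate with a certain conformal map, due to Gross \cite{Gr}, of which ours is a deformation. The gluing in Lemma \ref{ball} follows \cite{O2}, and the last step in the discussion of equality follows \cite{O1}. The main new ingredient is an explicit plurisubharmonic average of $\phi$, formula \eqref{E}, which can be seen as a continuous version of the two-point construction in \cite{Be}.

The inequalities are proved in section 2, and \eqref{funk} is deduced in Remark 1 there. Section 3 deals with equality, and in section 4 we relate the argument to those of \cite{Be} and \cite{O1}.

\section{The Mahler inequality with a parameter}

Throughout, $\phi:\R^n\to\R\cup\{+\infty\}$ is even, convex and lower semicontinuous, with $0<\int e^{-\phi}<\infty$. The last condition means that $\phi$ is finite near the origin and tends to infinity at infinity. The Legendre transform
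$$
\phi^*(\xi)=\sup_x\, (x\cdot\xi-\phi(x))
$$
then has the same properties. We write $I_K$ for the function that is $0$ on $K$ and $+\infty$ elsewhere, so that $I_K^*=h_K$. Fix $0\leq\rho<1$ and put
$$
H(x,\xi)=\phi(x)+\phi^*(\xi)-\rho\,x\cdot\xi,\qquad M_\rho(\phi)=\int_{\R^{2n}}e^{-H},\qquad \gamma=2\int_{-1}^1\frac{du}{1-\rho u}.
$$
Thus $\gamma^n$ is the right side of \eqref{main}. Adding a constant to $\phi$ does not change $H$, so we always take $\phi(0)=0$. Then $\phi$ and $\phi^*$ are nonnegative, and by Young's inequality
\be\label{young}
H\geq(1-\rho)(\phi(x)+\phi^*(\xi))\geq(1-\rho)|x\cdot\xi| .
\ee

\begin{thm}\label{A}
We have $M_\rho(\phi)\geq\gamma^n$. Equality holds if and only if, after a linear change of coordinates,
\be\label{extr}
\phi(x',x'')=I_K(x')+h_L(x''),\qquad (x',x'')\in\R^j\times\R^{n-j},
\ee
where $0\leq j\leq n$ and $K$ and $L$ are Hanner polytopes.
\end{thm}

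Give $\R^{2n}$ the symplectic form $\omega=\sum dx_j\wedge d\xi_j$. The ball of capacity $s$ is the set $B(s)=\{\pi(|x|^2+|\xi|^2)<s\}$, and its volume is $s^n/n!$.

\begin{thm}\label{B}
If $0<s<\gamma t$, then $B(s)$ embeds symplectically into $\{H<t\}$. In particular
$$
|\{H<t\}|\geq \frac{(\gamma t)^n}{n!}\quad\text{for all } t>0 .
$$
\end{thm}

The inequality in Theorem \ref{A} follows from this, since $M_\rho(\phi)=\int_0^\infty|\{H<t\}|e^{-t}dt$.

The proof of Theorem \ref{B} starts with a conformal map that depends only on $\rho$. A dot will denote the derivative with respect to the angle $\theta$. Let $c=\gamma/2\pi$ and $\kappa=c\rho$, and define $u(\theta)$ on $[0,\pi]$ by
\be\label{ode}
\dot u=-c(1-\rho u),\qquad u(0)=1 .
\ee
By the choice of $c$, $u$ decreases to $u(\pi)=-1$. We extend it to a continuous function on the circle by $u(\theta+\pi)=-u(\theta)$. Then $\dot u$ jumps by $-2c$ at $0$ and by $2c$ at $\pi$, so $\ddot u-\kappa\dot u=-2c(\delta_0-\delta_\pi)$. Taking Fourier coefficients we find that $u(\theta)=\Re F(e^{i\theta})$, where
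$$
F(\zeta)=\frac{4c}{\pi}\sum_{k>0,\ k\text{ odd}}\frac{\zeta^k}{k(k+i\kappa)},\qquad|\zeta|\leq1 .
$$
For $\rho=0$ this is the map from \cite{Gr} that is used in \cite{O1}. Write $F(e^{i\theta})=u+iv$ and
$$
G=\zeta F',\qquad a=1/G,\qquad b=F/G .
$$

\begin{lma}\label{lens}
The functions $a$ and $b$ are continuous for $0<|\zeta|\leq1$ and vanish at $\pm1$. They are holomorphic near all other points of this set, and $b$ is bounded. Moreover:

(i) $0<|a|\leq C\,\Re b/|\zeta|$ for $0<|\zeta|\leq1$, $\zeta\neq\pm1$.

(ii) $\sup_{1/2\leq r\leq1}|a'(re^{i\theta})|$ is an integrable function of $\theta$.

(iii) $F$ maps the upper half circle to the graph $v=\ell(u)$ of a continuous concave function on $[-1,1]$, smooth in the interior, with $\ell(-1)=-\ell(1)$. There are constants $c_\pm>0$ such that
$$
\ell'(\pm(1-\epsilon))=\mp c_\pm\log(1/\epsilon)+O(1)\quad\text{as }\epsilon\to0 .
$$
\end{lma}

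\begin{proof}
The power series shows that
\be\label{G}
\zeta G'+i\kappa G=\frac{4c}{\pi}\,\frac{\zeta}{1-\zeta^2},\qquad G=\frac{2c}{\pi}\log\frac{1+\zeta}{1-\zeta}+O(1).
\ee
By the differential equation, $G$ and $F$ continue holomorphically across the circle except at $\pm1$. On the circle $iG=\dot u+i\dot v$. The function $q=(1-\zeta^2)F'=(\zeta^{-1}-\zeta)G$ is continuous on the closed disk, and $\Re q(e^{i\theta})=-2\dot u\sin\theta>0$ for $e^{i\theta}\neq\pm1$. Hence $\Re q>0$ on the closed disk minus $\{\pm1\}$. On this set we therefore have $F'\neq0$ and, by \eqref{G},
$$
\Re\Big(1+\frac{\zeta F''}{F'}\Big)=\Re\frac{\zeta G'}{G}=\frac{4c}{\pi}\,\Re\frac1q>0 .
$$
Since $G\to\infty$ at $\pm1$ and $b(0)=1$, the first statements of the lemma follow. By the classical criterion for convex maps \cite[\S2.5]{Du}, $F$ is univalent and $D_r=F(\{|\zeta|<r\})$ is convex for $r\leq1$.

If $|\zeta|=r$, then $G(\zeta)$ is an outer normal of $D_r$ at $F(\zeta)$. So $\Re b/|a|=\Re(F\bar G)/|G|$ is the distance from the origin to a supporting line of $D_r$. This is at least $|F'(0)|r/4$ by Koebe's theorem, which gives (i).

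For $1/2\leq|\zeta|\leq1$ put $d=|1-\zeta^2|$. Then \eqref{G} gives first $|a|\leq C/\log(20/d)$ and then $|a'|=|a^2G'|\leq C/(d\log^2(20/d))$. The last expression is decreasing for $0<d\leq2$ and integrable at $0$, and $d\geq|\sin\theta|$. This gives (ii).

On the upper half circle $u$ is strictly decreasing and $\Im G=-\dot u>0$. Its image is therefore the upper boundary of $D_1$, the graph of a concave function $\ell$, and $\ell(-1)=-\ell(1)$ since $F$ is odd. Finally
$$
\ell'(u)=\frac{\Re G}{\dot u}=-\frac{2\log\cot(\theta/2)}{\pi(1-\rho u)}+O(1).
$$
Since $1-u$ is comparable to $\theta$ and $1+u$ to $\pi-\theta$, we get (iii) with $c_\pm=2/(\pi(1\mp\rho))$.
\end{proof}

Assume for the time being that $\phi$ is \emph{regular}, by which we mean that it is smooth on $\R^n$ and that its Hessian lies between two positive multiples of the identity. For $z=x+iy\in\C^n$ put
$$
Q=\frac{\Re(a(\zeta)z)}{\Re b(\zeta)}\in\R^n,\qquad f(z,\zeta)=\Re b(\zeta)\,\phi(Q).
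$$
By Lemma \ref{lens}, $|Q|\leq C|z|/|\zeta|$. The function $(X,T)\mapsto T\phi(X/T)$ is convex for $T>0$, and a convex function of the real part of a holomorphic map is plurisubharmonic. Hence $f$ is plurisubharmonic in $(z,\zeta)$ for $0<|\zeta|<1$. Since $a$ is odd while $b$ and $\phi$ are even, $f(z,-\zeta)=f(z,\zeta)$. Therefore
\be\label{E}
E(z,\sigma)=\frac{c(1-\rho^2)}{2}\int_0^\pi f(z,e^{\sigma+i\theta})\,d\theta,\qquad\sigma\leq0,
\ee
is a constant times an average over the whole circle. It follows that $E(z,\Re\lambda)$ is plurisubharmonic in $(z,\lambda)$ for $\Re\lambda<0$, and in particular that $E$ is convex in $\sigma$. By bounded convergence $E$ is continuous up to $\sigma=0$. The function $E_0=E(\cdot,0)$ is smooth, since $Q$ is real linear in $z$ with bounded coefficients when $|\zeta|=1$.

We shall compute the complex Hessian of $E_0$ and the derivative of $E$ at $\sigma=0$. Parametrize the upper half circle by $u\in(-1,1)$ and put $g(u)=\ell(u)-u\ell'(u)$. From $G=\dot v-i\dot u$ we get $\Re(az)=|a|^2|\dot u|(y-\ell'(u)x)$ and
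\be\label{Q}
\Re b=|a|^2|\dot u|\,g(u),\qquad Q=Q_u(z)=\frac{y-\ell'(u)x}{g(u)} .
\ee
By Lemma \ref{lens}, $g$ is positive, $g$ and $\ell'$ are integrable, and $Q_u\to\pm x$ as $u\to\pm1$. Let $\nu$ be the probability measure
$$
d\nu=\frac{1-\rho^2}{2}\,\frac{du}{(1-\rho u)^2}
$$
on $(-1,1)$, and define
$$
p_u=\nabla\phi(Q_u),\qquad P(z)=\int p_u\,d\nu,\qquad \Pi(z)=(x,P(z)).
$$
We use the normalization $dd^c=(i/\pi)\partial\bar\partial$.

\begin{lma}\label{darboux}
The map $\Pi$ is a diffeomorphism from $\C^n$ onto $\R^{2n}$, the function $E_0$ is strictly plurisubharmonic, and $\Pi^*\omega=\gamma\,dd^cE_0$.
\end{lma}

\begin{proof}
For fixed $x$, $P$ is the gradient of
\be\label{Phi}
\Phi(y)=\int g(u)\,\phi(Q_u(x+iy))\,d\nu .
\ee
Its Hessian $A_{jk}=\int\phi_{jk}(Q_u)g^{-1}d\nu$ is bounded below by a positive multiple of the identity. Hence $y\mapsto P$ is bijective with invertible derivative, and $\Pi$ is a diffeomorphism. The matrix $\partial P_j/\partial x_k=-\int\phi_{jk}(Q_u)\ell'g^{-1}d\nu$ is symmetric, so
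$$
\Pi^*\omega=\sum A_{jk}\,dx_j\wedge dy_k=\frac i2\sum A_{jk}\,dz_j\wedge d\bar z_k .
$$
On the other hand, by \eqref{Q} and \eqref{ode},
$$
\frac{\partial^2E_0}{\partial z_j\partial\bar z_k}=\frac{c(1-\rho^2)}{2}\int_0^\pi\phi_{jk}(Q)\frac{|a|^2}{4\,\Re b}\,d\theta
=\frac{c(1-\rho^2)}{8}\int_{-1}^1\frac{\phi_{jk}(Q_u)}{g\,\dot u^2}\,du=\frac{A_{jk}}{4c}.
$$
Thus $\Pi^*\omega=2c\,i\partial\bar\partial E_0=\gamma\,dd^cE_0$.
\end{proof}

For $(x,\xi)=\Pi(z)$ we put
$$
\Delta(x,\xi)=\int\phi^*(p_u)\,d\nu-\phi^*(\xi),\qquad \hat H(z)=H(x,\xi)+\Delta(x,\xi).
$$
Jensen's inequality gives $\Delta\geq0$. The function $\hat H$ is continuous and vanishes at the origin, and by \eqref{young} and Lemma \ref{darboux} it tends to infinity at infinity. The next lemma is the main point of the proof.

\begin{lma}\label{moment}
For every $z$, $\ \lim_{\sigma\uparrow0}\partial E(z,\sigma)/\partial\sigma=-\hat H(z)$.
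\end{lma}

\begin{proof}
Let $\zeta=e^{\sigma+i\theta}$, $p=\nabla\phi(Q)$ and $\Psi=\phi^*(p)F-p\cdot z$, where the product is complex bilinear. The derivatives of $T\phi(X/T)$ with respect to $X$ and $T$ are $p$ and $-\phi^*(p)$. Since $\zeta b'=1+F\zeta a'$ and $\dot a=i\zeta a'$,
$$
-\frac{\partial f}{\partial\sigma}=\phi^*(p)+\Re(\zeta a'\Psi)=\phi^*(p)+\Im(\dot a\Psi).
$$
For $\sigma$ near $0$, $p$ and $\Psi$ are bounded. By Lemma \ref{lens}(ii) we may therefore let $\sigma\to0$ under the integral sign, and it remains to integrate the right side over the upper half circle.

There $\dot F=i/a$, and the derivative of $\phi^*(p)$ is $Q\cdot\dot p$, because $\nabla\phi^*(p)=Q$. Hence
$$
a\dot\Psi=i\phi^*(p)-\dot p\cdot(az-bQ).
$$
By the definition of $Q$, $az-bQ=iW$ for a real vector $W$. Multiplying by $G$ and taking real parts we get $x-uQ=\dot uW$. Therefore
$$
\phi^*(p)+\Im(\dot a\Psi)=\frac{d}{d\theta}\Im(a\Psi)+\frac{\dot p\cdot(x-uQ)}{\dot u}.
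$$
Now put $S=(p\cdot x-u\phi^*(p))/(1-\rho u)$. Then
$$
\dot S=\frac{\dot p\cdot(x-uQ)}{1-\rho u}-\dot u\,\frac{\phi^*(p)-\rho\,x\cdot p}{(1-\rho u)^2},
$$
and by \eqref{ode} we arrive at
$$
\phi^*(p)+\Im(\dot a\Psi)=\frac{d}{d\theta}\Big(\Im(a\Psi)-\frac Sc\Big)+\frac{\phi^*(p)-\rho\,x\cdot p}{1-\rho u}.
$$
At both ends of the half circle $a\Psi\to0$. As $\theta\to0$ we have $u\to1$ and $p\to\nabla\phi(x)$, so $S\to\phi(x)/(1-\rho)$. As $\theta\to\pi$ we have $u\to-1$ and $p\to-\nabla\phi(x)$, so $S\to-\phi(x)/(1+\rho)$. The integral over $0<\theta<\pi$ is thus
$$
\frac{2\phi(x)}{c(1-\rho^2)}+\frac1c\int_{-1}^1\frac{\phi^*(p_u)-\rho\,x\cdot p_u}{(1-\rho u)^2}\,du=\frac{2}{c(1-\rho^2)}\,\hat H(z).
$$
In view of \eqref{E} this proves the lemma.
\end{proof}

We now use Kiselman's minimum principle \cite{Ki}. It says that if a function is plurisubharmonic on $\C^n\times\{\Re\lambda<0\}$ and independent of $\Im\lambda$, then its infimum over $\lambda$ is plurisubharmonic or identically $-\infty$. For $t>0$ let
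$$
\psi_t(z)=\inf_{\sigma\leq0}\,(E(z,\sigma)+t\sigma).
$$
Since $\phi$ is regular, and $b\to1$ and $\zeta a\to1/F'(0)$ as $\zeta\to0$, we have $E\geq C^{-1}e^{-2\sigma}|z|^2$ for $\sigma$ near $-\infty$. Locally in $z\neq0$ the infimum can therefore be taken over a fixed compact interval. So $\psi_t$ is finite, continuous and plurisubharmonic outside the origin.

If $\hat H(z)\geq t$, then $E(z,\sigma)+t\sigma$ is nonincreasing in $\sigma$, by convexity and Lemma \ref{moment}. If $0<|z|\leq1$ we can take $\sigma=\log|z|$, and then $Q$, and hence $E$, is bounded independently of $z$. Thus
\be\label{pole}
\psi_t=E_0\ \text{ on }\{\hat H\geq t\},\qquad\psi_t\leq t\log|z|+C\ \text{ for }0<|z|\leq1 .
\ee
A logarithmic pole of this kind gives rise to a symplectic ball. The argument is the one in \cite[\S2]{O2}, where earlier references can be found.

\begin{lma}\label{ball}
If $\phi$ is regular and $0<s<\gamma t$, then $B(s)$ embeds symplectically into $\{H+\Delta<t\}$. Consequently
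\be\label{strong}
\int_{\R^{2n}}e^{-H-\Delta}\geq\gamma^n .
\ee
\end{lma}

\begin{proof}
By Lemma \ref{darboux} it is enough to embed $B(s)$ into $U=\{\hat H<t\}$ with the form $\gamma\,dd^cE_0$. Choose $t'<t$, $0<\epsilon<1$ and $\tau$ with $s/\gamma<\tau<(1-\epsilon)t'$. The function $w_1=(1-\epsilon)\psi_{t'}+\epsilon E_0$ is continuous and strictly plurisubharmonic for $z\neq0$, and equals $E_0$ outside a compact subset of $U$. Fix $r$ with $\{|z|\leq r\}\subset U$ and let
$$
\chi_\delta=\frac\tau2\log(|z|^2+\delta^2)-C_1,\qquad 0<\delta\leq1,
$$
where $C_1$ is so large that $\chi_1<w_1$ on $|z|=r$. By \eqref{pole} there is an $r_0<r/2$, independent of $\delta$, such that $\chi_\delta>w_1$ for $|z|\leq2r_0$. Let $w_2=\max(w_1,\chi_\delta)$ for $|z|\leq r$ and $w_2=w_1$ elsewhere. This function is continuous and strictly plurisubharmonic on $\C^n$, and smooth outside a compact subset $N$ of $U\setminus\{|z|\leq r_0\}$.

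Take a cutoff function $\beta$, compactly supported in $U\setminus\{|z|\leq r_0\}$ and equal to 1 near $N$. Put $w=w_2+\beta(\tilde w_2-w_2)$, where $\tilde w_2$ is a mollification of $w_2$. Near $N$, $w=\tilde w_2$ is smooth and strictly plurisubharmonic. On the rest of the support of $\beta$, $\tilde w_2-w_2$ can be made as small as we like in $C^2$. We thus get a smooth strictly plurisubharmonic function $w$ that equals $\chi_\delta$ for $|z|<r_0$ and equals $E_0$ outside a compact subset of $U$.

All convex combinations of $dd^cE_0$ and $dd^cw$ are K\"ahler forms, and $d^c(w-E_0)$ has compact support in $U$. By Moser's argument \cite{Mo}, $(U,\gamma\,dd^cE_0)$ and $(U,\gamma\,dd^cw)$ are symplectomorphic. On $|z|<r_0$ the second form is the pull-back of $(i/2)\sum dz_j\wedge d\bar z_j$ by the embedding
$$
z\mapsto\sqrt{\gamma\tau/\pi}\;\frac{z}{\sqrt{|z|^2+\delta^2}} .
$$
The image is the ball of capacity $\gamma\tau r_0^2/(r_0^2+\delta^2)$, which is larger than $s$ when $\delta$ is small. This gives the embedding. Hence $|\{H+\Delta<t\}|\geq(\gamma t)^n/n!$, and \eqref{strong} follows on integrating against $e^{-t}$.
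\end{proof}

Since $\Delta\geq0$, Theorem \ref{B} is now proved for regular functions. For a general $\phi$, the functions $m_k(x)=\min_{x'}(\phi(x')+k|x-x'|^2/2)$ are even and convex, have Hessians at most $k$, and increase to $\phi$. Convolve $m_k$ with a radial mollifier supported in $|x|\leq1/k$, add $|x|^2/k$ and subtract the value at the origin. This gives regular functions $\phi_k$ with
\be\label{approx}
\big|\phi_k-m_k-|x|^2/k\big|\leq1/k .
\ee
They epi-converge to $\phi$, so by Wijsman's theorem $\phi_k^*$ epi-converges to $\phi^*$. We use this in the following form, see \cite[Theorems 7.17 and 11.34]{RW} and \cite[Theorem 24.5]{Ro}.

\smallskip
(a) If $x_k\to x$, then $\liminf\phi_k(x_k)\geq\phi(x)$.

(b) In the interior of the domain $\{\phi<\infty\}$, $\phi_k\to\phi$ locally uniformly. If $x_k$ tends to a point $x$ of this interior, then $\nabla\phi_k(x_k)$ is bounded and its limit points are subgradients of $\phi$ at $x$.

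(c) The same statements hold for $\phi_k^*$ and $\phi^*$.
\smallskip

In particular $\phi_k$ and $\phi_k^*$ are uniformly bounded near the origin, so they are both bounded below by $C^{-1}|\cdot|-C$. Let $H_k$ be the function $H$ associated with $\phi_k$. By \eqref{young} the sets $\{H_k\leq t\}$ are bounded uniformly in $k$, and $M_\rho(\phi_k)\to M_\rho(\phi)$ by dominated convergence.

Given $s<\gamma t$, choose $t'<t$ and $0<\lambda<1$ such that $s<\lambda^2\gamma t'$ and $t'(1+\frac{1-\lambda}{1-\rho})<t$. We claim that $\lambda\{H_k<t'\}\subset\{H<t\}$ for large $k$. Otherwise there are, along a subsequence, points $(x_k,\xi_k)\to(x,\xi)$ with $H_k(x_k,\xi_k)<t'$ and $H(\lambda x_k,\lambda\xi_k)\geq t$. By (a) and (c), $H(x,\xi)\leq t'$. Then $\lambda x$ and $\lambda\xi$ are interior points of the domains of $\phi$ and $\phi^*$, so $H$ is continuous at $(\lambda x,\lambda\xi)$. But convexity and \eqref{young} give
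$$
H(\lambda x,\lambda\xi)\leq\lambda H(x,\xi)+\rho\lambda(1-\lambda)\,x\cdot\xi<t,
$$
a contradiction. By Lemma \ref{ball}, $B(s)$ embeds into $\lambda\{H_k<t'\}$, and Theorem \ref{B} follows.

\medskip
{\bf Remark 1:} For a symmetric convex body $K$ we have $h_K(\xi)-\rho\,x\cdot\xi=h_{K-\rho x}(\xi)$, so
\be\label{body}
M_\rho(I_K)=n!\int_K|(K-\rho x)^\circ|\,dx=n!\int_K\int_{K^\circ}\frac{d\xi\,dx}{(1-\rho\,x\cdot\xi)^{n+1}} .
\ee
The second equality comes from the map $\xi\mapsto\xi/(1-\rho\,x\cdot\xi)$ of $K^\circ$ onto $(K-\rho x)^\circ$; cf. \cite{Fa}, \cite{FVW}. The left side of \eqref{funk} is therefore $\rho^nM_\rho(I_K)/n!$. Hence Theorem \ref{A} gives \eqref{funk}, and shows that equality for a single $\rho\in(0,1)$ forces $K$ to be a Hanner polytope. \qed

\medskip
{\bf Remark 2:} By Theorem \ref{B}, every nonincreasing function $\chi\geq0$ satisfies
$$
\int_{\R^{2n}}\chi(H)\geq\frac{\gamma^n}{(n-1)!}\int_0^\infty\chi(t)\,t^{n-1}dt .
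$$
For the functions \eqref{extr} there is equality when $\chi=e^{-t}$, so $|\{H<t\}|=(\gamma t)^n/n!$ for all $t$. The inequality is therefore sharp for every $\chi$, and the constant $\gamma$ in Theorem \ref{B} cannot be improved. \qed

\medskip
{\bf Remark 3:} The conjecture in \cite{FVW} also has a nonsymmetric part, with the simplex as minimizer. We do not prove that part. Our argument needs $\phi$ to be even, in order that \eqref{E} be an average over the whole circle. \qed

\section{The case of equality}

Call $\phi$ \emph{extremal} if $M_\rho(\phi)=\gamma^n$, and call a body $K$ extremal if $I_K$ is. The integral $M_\rho$ is invariant under linear changes of coordinates and under the Legendre transform, and it is multiplicative for sums of functions of separate variables. By \eqref{body}, $M_\rho(I_K)=M_\rho(I_{K^\circ})$ and $M_\rho(I_{[-1,1]})=\gamma$. Hence products and polars of extremal bodies are extremal, and so are all the functions \eqref{extr}.

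Conversely, let $\phi$ be extremal. Let $\phi_k$ be as in \eqref{approx}, and let $\Pi_k$, $\Phi_k$ and $\Delta_k$ be the corresponding objects from section 2. By \eqref{strong},
$$
0\leq\int e^{-H_k}(1-e^{-\Delta_k})\leq M_\rho(\phi_k)-\gamma^n\to0 .
$$
After passing to a subsequence we thus have $\Delta_k(x,\xi)\to0$ for almost all $(x,\xi)$ such that $x$ and $\xi$ are interior points of the domains of $\phi$ and $\phi^*$. We call the pairs for which this holds \emph{good}. Given a good pair, define $y_k$ and $p_k(u)$ by
$$
\Pi_k(x+iy_k)=(x,\xi),\qquad p_k(u)=\nabla\phi_k(Q_u(x+iy_k)),
$$
so that $\int p_k\,d\nu=\xi$. We shall use several times that, by concavity,
\be\label{tangent}
\ell(r)\leq g(u)+\ell'(u)\,r\qquad(|r|\leq1,\ |u|<1),
\ee
with equality when $r=u$.

\begin{lma}\label{bounded}
For a good pair, the sequences $y_k$ and $\Phi_k(y_k)$ are bounded.
\end{lma}

\begin{proof}
The point $y_k$ minimizes $\Phi_k(y)-\xi\cdot y$. Taking $r=\pm1$ in \eqref{tangent} we get $|\ell(1)-\ell'(u)|\leq g(u)$. For $y=\ell(1)x$ all the points $Q_u$ therefore lie on the segment $[-x,x]$, so $\Phi_k(y)\leq\phi_k(x)\int g\,d\nu$. The minimum is thus bounded above independently of $k$. On the other hand, $\phi_k^*$ is uniformly bounded on some ball $|\xi'-\xi|\leq\delta$. Inserting $\phi_k(Q_u)\geq\xi'\cdot Q_u-\phi_k^*(\xi')$ in \eqref{Phi} and maximizing over this ball we get $\Phi_k(y)-\xi\cdot y\geq\delta|y|-C$. Both claims follow.
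\end{proof}

The first step is a reduction from functions to bodies.

\begin{lma}\label{split}
After a linear change of coordinates, an extremal function has the form $I_K(x')+h_L(x'')$, where $K$ and $L$ are extremal bodies. One of the terms may be absent.
\end{lma}

\begin{proof}
Take a good pair such that $\phi$ is differentiable at $x$ and $\phi^*$ is differentiable at $\xi$. Then $w_k=\nabla\phi_k^*(\xi)$ tends to $w=\nabla\phi^*(\xi)$. We can write
$$
\Delta_k(x,\xi)=\int\big(\phi_k^*(p_k)-\phi_k^*(\xi)-w_k\cdot(p_k-\xi)\big)\,d\nu ,
$$
where the integrand is nonnegative. Along a subsequence it tends to zero for almost every $u$, and $y_k\to y$. Fix such a $u$, so close to $1$ or $-1$ that $Q_u(x+iy)$ is an interior point of the domain of $\phi$. By (b), $p_k(u)$ has a limit point $p$ which is a subgradient of $\phi$ at $Q_u(x+iy)$, and by (c)
$$
\phi^*(p)\leq\phi^*(\xi)+w\cdot(p-\xi)=w\cdot p-\phi(w).
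$$
When $u\to\pm1$ we have $Q_u\to\pm x$, so $p\to\pm\nabla\phi(x)$. Since $\phi^*$ is even and lower semicontinuous,
$$
\phi^*(\nabla\phi(x))+\phi(w)\leq\pm\,w\cdot\nabla\phi(x)
$$
for both signs. The two terms on the left are nonnegative, so they both vanish.

Let $Z=\{\phi=0\}$ and $Z'=\{\phi^*=0\}$. These sets are compact, convex and symmetric. By Young's inequality they are orthogonal to each other, and $\phi\geq h_{Z'}$. We have shown that $\nabla\phi(x)\in Z'$ for almost every $x$ in the domain of $\phi$, and at such points $\phi(x)=x\cdot\nabla\phi(x)\leq h_{Z'}(x)$. By lower semicontinuity, the domain of $\phi$ is closed and $\phi=h_{Z'}$ on it. In the same way $\phi^*=h_Z+I_N$, where $N$ is the domain of $\phi^*$. Taking Legendre transforms,
$$
\phi(x)=\min_{x'\in Z}h_N(x-x').
$$
The domain of $\phi$ is therefore $Z+V$, where $V=\{h_N<\infty\}$ is a symmetric convex cone, that is, a subspace. By orthogonality $\phi(x'+x'')=h_{Z'}(x'')$ for $x'\in Z$ and $x''\in V$. Since $\phi$ tends to infinity, $h_{Z'}$ is a norm on $V$, whereas it vanishes on the span of $Z$. These two subspaces thus meet only at $0$, and their sum is $\R^n$ because the domain of $\phi$ has interior points. So $\phi=I_K+h_L$ in suitable coordinates. Finally $M_\rho(\phi)=M_\rho(I_K)M_\rho(I_L)$, and the inequality already proved shows that both factors are extremal.
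\end{proof}

It remains to show that an extremal body is a Hanner polytope. For $\rho=0$ this is in \cite{O1}, and from here on we follow the plan of that proof, with \eqref{strong} in place of the volume estimate used there. Put $\ell_0(u)=\ell(u)-\ell(1)u$. This function is concave and vanishes at $\pm1$.

\begin{lma}\label{cheap}
Let $K$ be an extremal body and $x\in K$. Suppose that $h_K(\xi)=1$ and that $\xi$ is a finite sum $\sum s_j\eta_j$ with $s_j\geq0$ and $\eta_j\in K^\circ$. Then there is a probability measure $\mu$ on $K^\circ$ with barycenter $\xi$ such that
$$
\int\ell_0(x\cdot\eta)\,d\mu(\eta)\leq\sum s_j\,\ell_0(x\cdot\eta_j).
$$
\end{lma}

\begin{proof}
We claim that for all $x\in K$ and $\xi\in\R^n$ there are a vector $y$ and a positive measure $\mu$ on $K^\circ$, with mass $h_K(\xi)$ and $\int\eta\,d\mu=\xi$, such that
\be\label{dual}
y\cdot\eta\leq\ell(x\cdot\eta)\ \text{ for all }\eta\in K^\circ,\qquad\int\ell(x\cdot\eta)\,d\mu\leq y\cdot\xi .
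\ee
This gives the lemma with $\ell$ in place of $\ell_0$, which is equivalent since the linear term contributes the same amount to both sides. The first condition in \eqref{dual} confines $y$ to a bounded set. By compactness it is therefore enough to prove the claim for good pairs of $\phi=I_K$, which are dense in $K\times\R^n$.

By Lemma \ref{bounded} we may assume that $y_k\to y$. The same lemma, with (a) and Fatou's lemma, shows that $\int g\,I_K(Q_u(x+iy))\,d\nu<\infty$. So $Q_u(x+iy)\in K$ for almost all $u$, and by continuity for all $u\in(-1,1)$. This means that $y\cdot\eta\leq g(u)+\ell'(u)\,x\cdot\eta$ for $\eta\in K^\circ$. The choice $u=x\cdot\eta$ gives the first part of \eqref{dual}.

By \eqref{approx}, $\phi_k\leq\epsilon_k$ on $K$ with $\epsilon_k\to0$, and so $\phi_k^*\geq h_K-\epsilon_k$. Let $\mu_k$ be the image of the measure $h_K(p_k)\,d\nu$ under $u\mapsto p_k/h_K(p_k)$. Then $\int\eta\,d\mu_k=\xi$. The mass of $\mu_k$ is at least $h_K(\xi)$ and at most $\phi_k^*(\xi)+\Delta_k(x,\xi)+\epsilon_k$, so it tends to $h_K(\xi)$. Next, with $Q_u=Q_u(x+iy_k)$,
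$$
p_k\cdot Q_u=\phi_k(Q_u)+\phi_k^*(p_k)\geq h_K(p_k)-\epsilon_k ,
$$
that is,
$$
p_k\cdot y_k\geq g\,h_K(p_k)+\ell'\,x\cdot p_k-\epsilon_kg .
$$
We apply \eqref{tangent} with $r=x\cdot p_k/h_K(p_k)$ at the points where $p_k\neq0$, and integrate. The result is
$$
\xi\cdot y_k\geq\int\ell(x\cdot\eta)\,d\mu_k-\epsilon_k\int g\,d\nu .
$$
Any weak limit point $\mu$ of $\mu_k$ now has the required properties.
\end{proof}

\begin{lma}\label{median}
Let $K$ be an extremal body and put $\|\xi\|=h_K(\xi)$. Then for any three points $\xi_1,\xi_2,\xi_3$ there is a point $m$ such that $\|\xi_i-m\|+\|m-\xi_j\|=\|\xi_i-\xi_j\|$ whenever $i\neq j$.
\end{lma}

\begin{proof}
If two of the points coincide we let $m$ be that point. Otherwise we may assume that the points are $0$, $\xi$ and $\xi'$, with $\|\xi\|=1$. Put
$$
\alpha=\|\xi'\|,\qquad\beta=\|\xi-\xi'\|,\qquad\delta=(\alpha+\beta-1)/2\geq0,
$$
and let $S$ be the compact convex set of all $m$ with $\|m\|\leq\alpha-\delta$ and $\|\xi-m\|\leq\beta-\delta$. By the triangle inequality it suffices to find $m\in S$ with $\|\xi'-m\|\leq\delta$.

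The body $\tilde K\subset\R^{n+1}$ with polar $K^\circ\times[-1,1]$ is extremal. For $x\in K$ and small $\epsilon>0$ we apply Lemma \ref{cheap} to the point $(\epsilon x,1-\epsilon)\in\tilde K$ and the decomposition
$$
(\xi,\alpha-\beta)=\alpha\,(\xi'/\alpha,1)+\beta\,((\xi-\xi')/\beta,-1).
$$
This is allowed, since $h_{\tilde K}(\xi,\alpha-\beta)=\max(1,|\alpha-\beta|)=1$. Because $\ell_0$ is concave, we can split each point of $K^\circ\times[-1,1]$ between the top and the bottom and assume that $\mu$ is carried by $K^\circ\times\{\pm1\}$. The barycenter condition shows that the top has mass $\alpha-\delta$ and the bottom has mass $\beta-\delta$. If $m$ is the integral over the top of the component in $K^\circ$, then the corresponding integral over the bottom is $\xi-m$. Hence $m\in S$.

The scalar product of $(\epsilon x,1-\epsilon)$ and $(\eta,\pm1)$ is $\pm(1-\epsilon r)$, where $r=1\mp x\cdot\eta\in[0,2]$. By Lemma \ref{lens}(iii),
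$$
\ell_0(\pm(1-\epsilon r))=c_\pm\,r\,\epsilon\log(1/\epsilon)+O(\epsilon)
$$
uniformly in $r\in[0,2]$. After division by $\epsilon\log(1/\epsilon)$, the inequality of Lemma \ref{cheap} becomes
$$
c_+(\alpha-\delta-x\cdot m)+c_-(\beta-\delta+x\cdot(\xi-m))\leq c_+(\alpha-x\cdot\xi')+c_-(\beta+x\cdot(\xi-\xi'))+o(1).
$$
This simplifies to $x\cdot\xi'\leq x\cdot m+\delta+o(1)$. Letting $\epsilon\to0$ we find that $x\cdot\xi'\leq h_S(x)+\delta$ for all $x\in K$. Since $h_{K^\circ}=1$ on $\partial K$, this says that $\xi'\in S+\delta K^\circ$, as required.
\end{proof}

The lemma implies that any three pairwise intersecting closed balls for the norm $h_K$ have a common point. Indeed, let the centers be $\xi_i$ and the radii $r_i$, and put $d_i=\|\xi_i-m\|$. Then $r_i+r_j\geq d_i+d_j$ for $i\neq j$, so $r_i<d_i$ for at most one $i$. If there is no such $i$, then $m$ is a common point. If there is one, we get a common point by moving $m$ the distance $d_i-r_i$ towards $\xi_i$.

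By a theorem of Hansen and Lima \cite[Corollary 7.4]{HL}, a finite dimensional real normed space with this intersection property is built from copies of $\R$ by $\ell_1$- and $\ell_\infty$-sums. Hence $K^\circ$, and therefore $K$, is a Hanner polytope. Together with Lemma \ref{split} this finishes the proof of Theorem \ref{A}.

\section{Comparison with earlier proofs}

Let $\rho=0$. Berndtsson's map in \cite{Be} sends a pair of points to their midpoint and half the difference of the gradients of $\phi$ at the two points. If we call the points $x+y$ and $x-y$ and use that $\nabla\phi$ is odd, this is
$$
(x,y)\mapsto\Big(x,\ \frac{\nabla\phi(y+x)+\nabla\phi(y-x)}{2}\Big).
$$
The formula \eqref{Q} for $Q_u$ makes sense for other concave functions $\ell$, and for $\ell(u)=1-|u|$ it gives $Q_u=y\pm x$. So Berndtsson's map is our $\Pi$ with the domain $D_1$ replaced by a square, and Lemma \ref{darboux} corresponds to his observation that the map gives Darboux coordinates. He then applies convexity to both $\phi$ and $\phi^*$, and bounds the resulting integral below by a complex integral. With our $\ell$ the curve $Q_u$ ends at $\pm x$, so that $\phi(x)$ appears exactly, as a boundary term in Lemma \ref{moment}. The equation \eqref{ode} is what makes the same measure $\nu$ occur in Lemmas \ref{darboux} and \ref{moment}, so that Jensen's inequality can be applied to $\phi^*$.

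To see the link with \cite{O1} and \cite{O2}, put $\phi=I_K$ in \eqref{E}. Then $E(z,\sigma)$ is finite precisely when $\Re(a\,\eta\cdot z)\leq\Re(aF)$ on the circle $|\zeta|=e^\sigma$ for all $\eta\in K^\circ$. These inequalities describe the supporting half planes of $D_{e^\sigma}$, so $E(\cdot,\sigma)$ is the indicator of
$$
\{z\in\C^n;\ \eta\cdot z\in\overline{D_{e^\sigma}}\ \text{ for all }\eta\in K^\circ\},
$$
and $\psi_t(z)=t\max_{\eta\in K^\circ}\log|F^{-1}(\eta\cdot z)|$ where it is finite. For a polytope $K$ and $\sigma=0$ this set is the closure of the domain studied in \cite{O1} and \cite{O2}. There the role of $\psi_t$ is played by the sums $\sum_j|F^{-1}(\eta_j\cdot z)|^{2k}$ over the vertices $\eta_j$ of $K^\circ$, and the sharp constant is reached in the limit $k\to\infty$. For regular functions the identity in Lemma \ref{moment} takes the place of this limit.

\begin{thebibliography}{99}

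\bibitem{Be} B. Berndtsson, \emph{Complex integrals and Kuperberg's proof of the Bourgain--Milman theorem}, Adv. Math. 388 (2021).

\bibitem{BM} J. Bourgain and V. D. Milman, \emph{New volume ratio properties for convex symmetric bodies in $\R^n$}, Invent. Math. 88 (1987), 319--340.

\bibitem{Du} P. L. Duren, \emph{Univalent Functions}, Springer, 1983.

\bibitem{Fa} D. Faifman, \emph{A Funk perspective on volume, projective invariance and polarity}, J. Differential Geom. 127 (2024).

\bibitem{FVW} D. Faifman, C. Vernicos and C. Walsh, \emph{Volume growth of Funk geometry and the flags of polytopes}, arXiv:2306.09268.

\bibitem{FGMR} M. Fradelizi, Y. Gordon, M. Meyer and S. Reisner, \emph{The case of equality for an inverse Santal\'o functional inequality}, Adv. Geom. 10 (2010), 621--630.

\bibitem{FM} M. Fradelizi and M. Meyer, \emph{Some functional inverse Santal\'o inequalities}, Adv. Math. 218 (2008), 1430--1452.

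\bibitem{Gr} R. Gross, \emph{A conformal Skorokhod embedding}, Electron. Commun. Probab. 24 (2019).

\bibitem{HL} A. B. Hansen and \AA. Lima, \emph{The structure of finite dimensional Banach spaces with the 3.2. intersection property}, Acta Math. 146 (1981), 1--23.

\bibitem{Ki} C. O. Kiselman, \emph{The partial Legendre transformation for plurisubharmonic functions}, Invent. Math. 49 (1978), 137--148.

\bibitem{Ku} G. Kuperberg, \emph{From the Mahler conjecture to Gauss linking integrals}, Geom. Funct. Anal. 18 (2008), 870--892.

\bibitem{Mo} J. Moser, \emph{On the volume elements on a manifold}, Trans. Amer. Math. Soc. 120 (1965), 286--294.

\bibitem{O1} OpenAI, \emph{The symmetric Mahler conjecture and its equality cases}, preprint, September 2026, github.com/openai/math.

\bibitem{O2} OpenAI, \emph{Symplectic balls in symmetric polar products}, preprint, September 2026, github.com/openai/math.

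\bibitem{Ro} R. T. Rockafellar, \emph{Convex Analysis}, Princeton University Press, 1970.

\bibitem{RW} R. T. Rockafellar and R. J-B Wets, \emph{Variational Analysis}, Springer, 1998.

\bibitem{Wi} M. Winter, \emph{A relation between Mahler volume and flag number for convex polytopes}, arXiv:2610.09990.

\end{thebibliography}

\end{document}
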